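\documentclass[oneside,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spin}{Spin}

\begin{document}

\title{The framed bordism classes of compact Lie groups of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Becker and Schultz conjectured that a compact connected Lie group of large rank, framed by left translation, is a framed boundary. Its bordism class is shown here to have order at most two, which proves the conjecture at all odd primes. The conjecture is proved in full for groups with trivial centre and for simple groups which are not simply connected. The main tool is a binomial formula for free two-sided actions.
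\end{abstract}

\maketitle

\section{Introduction}

Throughout, $G$ is a compact connected Lie group of dimension $d$. Left translation trivializes its tangent bundle, and the Pontryagin--Thom construction then gives an element
\[ [G]\in\pi_d^S \]
of the stable homotopy groups of spheres, whose sign depends on an orientation. The problem of identifying these elements goes back to Gershenson \cite{ger} and to Atiyah and Smith \cite{as}.

In low rank the elements are often non-zero. The circle and $SU(2)$ represent the Hopf classes $\eta$ and $\nu$. The groups $SU(3)$, $Sp(2)$, $G_2$, $SU(4)$ and $Sp(3)$ do not bound either; see \cite{wood}, \cite{bs} and the table in \cite{ossa}. Becker and Schultz \cite{bs} conjectured that
\begin{equation}\label{eq:conj}
[G]=0\quad\text{whenever the rank of $G$ is sufficiently large.}
\end{equation}
Two general results point in this direction. Knapp \cite{knapp} proved that the Adams--Novikov filtration of $[G]$ is at least the rank of $G$. Ossa \cite{ossa} proved that, for $d>0$,
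\begin{equation}\label{eq:ossa}
72\,[G]=0 .
\end{equation}

Later work has dealt with particular simple groups. Astey, Guest and Pastor \cite{agp} looked for null-bordisms among disc bundles. Minami treated the $3$-components of $SO(2n+1)$ and $Sp(n)$ in \cite{m03}. In \cite{m07} he treated the families $SO(8n+1)$, $SO(32n+3)$, $Sp(8n)$ and $SU(8n+1)$, and quoted the vanishing of $[SO(2n)]$ from earlier work. His paper \cite{m16} asserts that $[G]=0$ for $SU(n)$, $SO(n)$ and $\Spin(n)$ with $n\ge 8$, for $Sp(n)$ with $n\geq4$, and for $F_4$, $E_6$, $E_7$ and $E_8$. The revised proof of that assertion in \cite{m22} meets a difficulty explained in Remark \ref{rem:minami}, so none of these vanishing statements is used below. They do not in any case cover the remaining quotients of the classical groups, or central products.

The main result, Theorem \ref{thm:main}, is that
\begin{equation}\label{eq:two}
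2\,[G]=0\quad\text{for every $G$ of sufficiently large rank,}
\end{equation}
and that (\ref{eq:conj}) holds for all groups with trivial centre and for all simple groups which are not simply connected. It is shown also that $[Sp(n)]=0$ for all $n$ outside a set of density zero. The factor $2$ in (\ref{eq:two}) is not removed in general, and no explicit bound on the rank is obtained. The cases left open are listed in Section \ref{sec:left}.

The proof has two parts. In Sections \ref{sec:bundles} and \ref{sec:quotients}, a central quotient is regarded as a frame bundle over a lens space. A null-bordism of the lens space relates the class of the quotient to that of its cover. In Sections \ref{sec:binomial} and \ref{sec:standard}, a small group acts freely on a large one from both sides, as in the construction of Gromoll and Meyer \cite{gm}. An associated bundle of groups carries a family of framings, in a $p$-local sense, among which are representatives of the multiples $\binom km[G]$. Diffeomorphisms of the bundle identify different members of the family, and so force these multiples to vanish.

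\section{Circle bundles and frame bundles}\label{sec:bundles}

\subsection{The $J$-homomorphism and circle bundles}
A statement holds \emph{at $p$} if it holds after localization at the prime $p$. Stable cohomotopy is written $\pi^*$ and realification is written $r$.

Let $F$ be a real vector bundle of dimension $d$ over a space $Z$. An \emph{$F$-structure} on a closed $d$-manifold $Y$ is a map $Y\to Z$ together with a stable isomorphism between $TY$ and the pullback of $F$. It determines a bordism class in $\pi_0(Z^{-F})$. If the isomorphism is altered by $\omega\in KO^{-1}(Y)$, then the fundamental class is capped with the unit $J(\omega)\in\pi^0(Y)$. Here $J$ is the $J$-homomorphism, which takes sums to products.

Suppose that $\omega$ is the class of an isometry $\alpha$ of a vector bundle $A$ over $Y$. The linear homotopy from $1$ to $\alpha$ is a fibrewise map $S(A)\times[0,1]\to A$, whose zeros lie at time $1/2$ and form the set
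\begin{equation}\label{eq:coincidence}
\{v\in S(A):\alpha v=-v\}.
\end{equation}
When these zeros are transverse, the manifold (\ref{eq:coincidence}) with its induced structure represents $(J(\omega)-1)\cap[Y]$.

One case is standard, \cite{ls}, \cite{ossa}. For $a\in K^0(X)$, multiplication by $z\in S^1$ is an automorphism of $a$ over $S^1\times X$. Applying $J-1$ to its realification defines a natural homomorphism
\begin{equation}\label{eq:j}
j\colon K^0(X)\longrightarrow\pi^{-1}(X),\qquad j(1)=\eta .
\end{equation}
For a line bundle $\xi$ over a closed manifold $X$, the class $j(\xi)\cap[X]$ is represented, up to a universal sign, by the circle bundle $S(\xi)$. The tangents along the fibres are trivialized by the circle action.

\begin{lem}\label{lem:cover}
Let $C$ be a finite central subgroup of $G$ of order prime to $p$. Then $[G]=|C|\,[G/C]$ at $p$.
\end{lem}

\begin{proof}
The class $[G]$ is the value on $[G/C]$ of the transfer class of the covering. That class is pulled back from $BC$, which is stably a point at $p$.
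\end{proof}

\subsection{Frame bundles}
Let $\Gamma$ be a compact connected Lie group. Let $V$ be an orthogonal representation on whose unit sphere $\Gamma$ is transitive, and let $\Gamma_0$ be the stabilizer of a unit vector $v$. A \emph{$\Gamma$-structure} on a manifold $W$ of dimension $\dim V$ is a principal $\Gamma$-bundle $P$ with a stable isomorphism $TW\cong P\times_\Gamma V$.

Let $C$ be a finite central subgroup of $\Gamma$ acting freely on $S(V)$, and set $M=S(V)/C$. Then $TM\oplus\R$ is associated to the $\Gamma$-bundle $S(V)\times_C\Gamma$. The next lemma is a relative form of the Euler characteristic argument of Becker and Schultz \cite{bs}.

\begin{lem}\label{lem:frame}
Suppose that $k\geq0$ copies of $M$ form the boundary of a compact manifold $W$ over which the $\Gamma$-structure extends. Then
\[ k\,[\Gamma/C]=e\,[\Gamma] \]
for some integer $e$. If the isomorphism $TW\cong P\times_\Gamma V$ is given unstably, then $e=\pm\chi(W)$.
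\end{lem}

\begin{proof}
Extend the outward normal field to a section $s$ of $P\times_\Gamma V$ transverse to zero, and delete small discs about its zeros. Over what remains, the frames carrying $v$ to $s/|s|$ form a principal $\Gamma_0$-bundle. Its total space is framed, since its tangent bundle is stably the product bundle with fibre $V\oplus\operatorname{Lie}(\Gamma_0)$.

Over a copy of $M$, the total space is $\Gamma/C$ and the framing is left invariant. About a zero, coordinates may be chosen in which $s$ is the identity map of $V$. The corresponding boundary component is then $\Gamma$ with its left invariant framing, oriented according to the index of the zero. The last assertion is the Poincar\'e--Hopf theorem.
\end{proof}

The quotients $SU/SU(n)$ and $Sp/Sp(n)$ are $2n$-connected and $(4n+2)$-connected respectively. So for $\Gamma=SU(n)\times K$ acting on $\C^n$, the hypothesis of the lemma says only that $k[M]=0$ in $\Omega^{SU}_{2n-1}(BK)$. For $\Gamma=Sp(n)\times K$ acting on $\HH^n$, it says that $k[M]=0$ in $\Omega^{Sp}_{4n-1}(BK)$.

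\section{The central quotients of the classical groups}\label{sec:quotients}

\subsection{Notation and results}
Let $G_1$ be the universal cover of a simple normal subgroup of $G$, and let $K$ be the identity component of the centralizer of that subgroup. Then
\begin{equation}\label{eq:central}
G=(G_1\times K)/D .
\end{equation}
Here $D$ is a central subgroup of $G_1$, embedded as the graph of a homomorphism $\tau$ from $D$ to the centre of $K$. The image of $\tau$ lies in a maximal torus $T$ of $K$. No hypothesis of large rank is made in this section.

\begin{thm}\label{thm:quotients}
Let $G$ be as in {\rm(\ref{eq:central})}.
\begin{enumerate}
\item If $G_1=SU(n)$, then $[G]$ is a multiple of $[SU(n)][K]$.
\item If $G_1=Sp(n)$ and $D\neq1$, then $2[G]$ is a multiple of $[Sp(n)][K]$. Moreover $[PSp(n)]$ is a multiple of $[Sp(n)]$. For odd $n$, at the prime $2$,
\[ 2[G]=4[Sp(n)][K]\quad\text{and}\quad [PSp(n)]=2[Sp(n)]. \]
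\item If $G_1=\Spin(2n)$, then $2[G]=0$. Moreover $[PSO(2n)]=n[SO(2n)]$. For even $n$, the groups $SO(2n)$, $PSO(2n)$ and the half-spin groups are framed boundaries.
\end{enumerate}
\end{thm}

\subsection{The unitary case}
It suffices to work at one prime $p$ at a time. By Lemma \ref{lem:cover}, it may be assumed that $p$ divides $|D|$. Then $p$ is odd or $n$ is even.

Take $\Gamma=SU(n)\times K$ and $C=D$. The homomorphism $\tau$ extends to a homomorphism $U(1)\to T$, so the class of the lens space $M$ comes from $\Omega^{SU}_{2n-1}(\C P^\infty)$. By Lemma \ref{lem:frame}, it is enough to see that this group vanishes at $p$.

According to Conner and Floyd \cite{cf}, the group $\Omega^{SU}_{2n-1}$ is a $2$-group which is zero for even $n$, and the homotopy of $MSU\wedge(S^0\cup_\eta e^2)$ lies in even degrees. Now group the cells of $\C P^\infty$ in pairs, as is done for $bo$ in \cite[Theorem 2.1]{abb}:
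\[ \C P^{2i}/\C P^{2i-2}\simeq S^{4i-2}\cup_\eta e^{4i}. \]
It follows that the reduced $SU$-bordism of $\C P^\infty$ lies in even degrees. This proves (1).

\subsection{The symplectic case}
Take $\Gamma=Sp(n)\times K$ and $V=\HH^n$, with scalars acting on the right. Then $M=\R P^{4n-1}$. Extend $\tau$ to $U(1)$, and let $S\subset\Gamma$ be the circle of elements $(z\cdot1,\tau(z))$. It contains $D$.

The manifold $B=S\backslash S(V)$ carries the $\Gamma$-bundle $S(V)\times_S\Gamma$, and $TB\oplus\R^2$ is the associated quaternionic bundle. If $\xi$ is the Hopf bundle over $B$, then $M=S(\xi^2)$. Hence
\[ [M]=\pm j(\xi^2)\cap[B]\quad\text{in}\quad\Omega^{Sp}_{4n-1}(BK). \]
The class $2j(\xi^2)=j(2\xi^2)$ is obtained by applying $J-1$ to a quaternionic automorphism of $\xi^2\otimes_\C\HH$. Such an automorphism preserves the $MSp$ Thom class, so $2j(\xi^2)$ maps to zero in $MSp^{-1}(B)$. Therefore $2[M]=0$, and Lemma \ref{lem:frame} gives the first assertion of (2).

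When $K=1$, the manifold $M$ itself bounds. To see this, let $Sp(1)\subset Sp(n)$ be the diagonal subgroup and $\fh$ its adjoint representation. Set
\[ Y=S(V)\times_{Sp(1)}Sp(1), \]
the action on the second factor being conjugation. Left translation in the fibres gives $TY\oplus\R\cong V$, so $Y$ is an $Sp$-manifold. Let $\alpha$ be the automorphism of the bundle $\fh$ given at $[x,h]$ by $\Ad(h)$.

For each $v\in S(\fh)$, the map $h\mapsto hvh^{-1}$ is a submersion onto $S(\fh)$. So the set (\ref{eq:coincidence}) is cut out transversely. In each fibre it consists of the orthonormal pairs $(h,v)$ of imaginary quaternions, and these form one free orbit of $SO(3)$. The set is therefore $S(V)\times_{Sp(1)}SO(3)=M$. Two equivariant stable isomorphisms over a free orbit differ by a constant matrix, so the structure induced on $M$ is the given one up to sign. Thus
\[ [M]=\pm(J(\alpha)-1)\cap[Y]. \]

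It remains to use the fact, due to Stong \cite{stong}, that $\fh$ is $MSp$-orientable over $BSp(1)$. Indeed, for the universal line bundle $\lambda$, the projective bundle of $\lambda\oplus\lambda$ is the fibrewise one-point compactification of $\End(\lambda)=\R\oplus\fh$. The Pontryagin class of the tautological line, minus that of $\lambda$, is a Thom class. The bundle over $Y\times S^1$ obtained by clutching $\fh$ with $\alpha$ is associated to an $Sp(1)$-bundle, so it too has a Thom class. This says that $J(\alpha)$ maps to $1$ in $MSp^0(Y)$. Hence $[M]=0$, and $[PSp(n)]$ is a multiple of $[Sp(n)]$.

For odd $n$ and arbitrary $K$, the method of \cite{ossa} applies. The left invariant framing descends to $X=S\backslash\Gamma$. If $\xi$ now denotes the canonical line bundle over $X$, then $\Gamma=S(\xi)$ and $G=S(\xi^2)$. The standard representation of $Sp(n)$ gives $n(\xi+\xi^{-1}-2)=0$ in $K^0(X)$. So $\xi^2=2\xi-1$ at $2$, and (\ref{eq:j}) yields
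\[ [G]=2[\Gamma]+\eta[X]\quad\text{at }2. \]
Doubling gives $2[G]=4[\Gamma]$. If $K=1$, then $X$ is the sphere bundle of $\fh$ over $Sp(1)\backslash Sp(n)$. Its framing extends over the disc bundle, so $[X]=0$. This proves (2).

\subsection{The orthogonal case}
Let $z$ generate the kernel of $\Spin(2n)\to SO(2n)$. Take $V=\R^{2n}$ and
\[ \Gamma=(\Spin(2n)\times K)/(D\cap\langle z\rangle). \]
Lemma \ref{lem:frame}, applied to the closed spin manifold $S^{2n}$, gives $2[\Gamma]=0$. Either $G=\Gamma$, or $G=\Gamma/C$ where $C$ has order two and acts on $V$ by $\pm1$. In the second case $M=\R P^{2n-1}$ bounds the disc bundle $W$ of $\mathcal O(-2)$ over $\C P^{n-1}$. Here $\chi(W)=n$ and $H^3(W,M;\Z)=0$.

The $\Gamma$-structure on $M$ reduces to the image $\Gamma_T$ of $\Spin(2n)\times T$, and it is extended over $W$ as follows. If $z\in D$, the kernel of $\Gamma_T\to SO(2n)$ is the torus $T$. The only obstruction then lies in $H^3(W,M;\pi_1T)=0$.

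If $z\notin D$, then $\Gamma_T=\Spin(2n)\times T$, and $D$ is generated by a lift of $-1$ of order two. So $n$ is even. The $T$-bundle extends as before. The manifold $W$ is spin because $c_1(W)$ is divisible by $n-2$. The two spin structures on $M$ correspond to the two lifts of $-1$, and an outer automorphism of $\Spin(2n)$ exchanges these lifts. After replacing $G$ by an isomorphic group, the given spin structure is therefore the one which extends.

In both cases $[G]=\pm n[\Gamma]$. This proves $2[G]=0$, the formula for $PSO(2n)$, and the assertion about half-spin groups. Finally, Lemma \ref{lem:frame} applied to $\C P^n$ gives $(n+1)[SO(2n)]=0$, so $[SO(2n)]=0$ for even $n$. The proof of Theorem \ref{thm:quotients} is complete. \hfill$\square$

\section{A binomial formula for two-sided actions}\label{sec:binomial}

\subsection{Notation and results}
Two situations are treated together.
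\begin{enumerate}
\item[(a)] The group $H$ is $Sp(m)$ and $\F=\HH$. The group $G$ is given with a surjection onto $SU(n)$, $Sp(n)$ or $SO(n)$. A representation of $H$ is called \emph{admissible} if it is complex, quaternionic or real, respectively.
\item[(b)] The group $H$ is $O(2)$, with $m=2$ and $\F=\R$. The group $G$ is $SO(n)$, and admissible means real.
\end{enumerate}
Let $\rho$ be the defining representation of $H$ on $\F^m$. Write
\[ \End_\F(\rho)=\fh\oplus\fs \]
for the splitting into skew-adjoint and self-adjoint parts. Thus $\fh$ is the adjoint representation.

In case (a), let $\theta$ be $\rho$, regarded as an admissible representation. Fix a finite list, possibly empty, of admissible representations $W_i$, and let $\alpha_i(h)$ denote the action of $h$ on $W_i$. In case (b), let $\delta$ be the determinant and $\theta=\rho\oplus\delta$. Here the list has the single member $W_1=\rho\otimes\delta$, with $\alpha_1(h)=h\otimes1$.

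For a positive multiple $Q$ of $4$ and $n\geq\dim\theta+Q\sum\dim W_i$, form the admissible representations
\[ E=\bigoplus_iW_i^{\oplus Q}\oplus(\text{trivial}),\qquad
E'=\theta\oplus\bigoplus_iW_i^{\oplus Q}\oplus(\text{trivial}), \]
both of dimension $n$. They determine homomorphisms $\varphi,\varphi'\colon H\to G$. In case (a) these are lifted to the corresponding simple factor of $G$, which is possible because $H$ is simply connected. Let $H$ act on $G$ by
\[ k\cdot g=\varphi'(k)\,g\,\varphi(k)^{-1}. \]
An element $k\neq1$ fixes a smaller subspace of $E'$ than of $E$, so the action is free. Set
\[ X=H\backslash G,\qquad Y=H\backslash(G\times H), \]
where $H$ acts on the second factor by conjugation. Then $Y$ is a closed manifold of dimension $d$, fibred over $X$.

A representation of $H$ and its associated vector bundles are denoted by the same letter. The point $g$ supplies an isomorphism $E\cong E'$ over $X$. Therefore
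\begin{equation}\label{eq:theta}
\text{$\theta$ is stably trivial over $X$, as a bundle of admissible type.}
\end{equation}

Suppose that $U$ is a real representation and $\alpha\colon H\to O(U)$ is a map satisfying $\alpha(khk^{-1})=k\alpha(h)k^{-1}$. Then $\alpha$ is an automorphism of the bundle $U$ over $Y$. Let $\cA\subset KO^{-1}(Y)$ be the subgroup generated by the classes of all such automorphisms. The following members of $\cA$ are needed.
\begin{enumerate}
\item The class $\beta U$ is given by the action of $h$ on $U$. It is additive in $U$.
\item For an $\F$-representation $A$, the class $\beta\rho\otimes A$ is given by $a\mapsto ha$ on $\Hom_\F(A,\rho)$. It is additive in $A$, and depends only on the class of $A$ in $KO(X)$ or $KSp(X)$. The same notation is used with other representations in place of $\rho$.
\item The class $\omega(A)$ is $\beta\rho\otimes(A-\rho)$, and $\omega(k)$ means $\omega(\F^k)$.
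\item Let $H$ act on the Lie algebra $\fg$ of $G$ through $\Ad\circ\varphi$. Let $w_i(h)$ act by $\alpha_i(h)$ on one copy of $W_i$ in $E$, and trivially on its complement. Then $\lambda_i$ is the class of $\Ad(w_i(h))$ on $\fg$.
\end{enumerate}
Conjugation on $\End_\F(\rho)$ is the product of a left and a right multiplication, and taking adjoints exchanges the two. So
\begin{equation}\label{eq:end}
\beta\fh+\beta\fs=2\,\beta\rho\otimes\rho .
\end{equation}

\begin{thm}\label{thm:binomial}
Fix $H$, the list $\{W_i\}$ and a prime $p$, with $p=2$ in case {\rm(b)}. There is a value of $Q$, independent of $n$ and $G$, for which there exists a function
\[ f\colon\cA\otimes\Z_{(p)}\longrightarrow\pi^S_d\otimes\Z_{(p)} \]
with the following properties.
\begin{itemize}
\item[(I)] For $k\geq0$, $f(\omega(k))=c_k[G]$. Here $c_k=\pm\binom km$ in case {\rm(a)}, and $c_k\equiv\binom km$ modulo $2$ in case {\rm(b)}.
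\item[(II)] If $A$ is an $\F$-representation of dimension less than $m$, then
\[ f\bigl(\beta\fs-\beta\rho\otimes(A+\rho)\bigr)=0 . \]
\item[(III)] The periods of $f$ form a $\Z_{(p)}$-submodule $\cN$ of finite index. It contains every $\lambda_i$. It contains also $\beta(\psi^lU-U)$ for all $U\in RO(H)$ and all $l$ prime to $p$.
\end{itemize}
\end{thm}

A \emph{period} is an element $\omega'$ such that $f(\omega+\omega')=f(\omega)$ for all $\omega$. The function $f$ is not additive. It is constructed first, together with (III), and is then evaluated.

\subsection{The construction of $f$ and the proof of (III)}
The left invariant trivialization $TG\cong G\times\fg$ is $H$-equivariant. It gives $TX\oplus\fh\cong\fg$. Left translation in the fibres of $Y\to X$ then gives
\begin{equation}\label{eq:TY}
TY\cong TX\oplus\fh\cong\fg .
\end{equation}
Define diffeomorphisms of $G\times H$ by
\[ \Phi_i(g,h)=\bigl(w'(h)\,g\,w_i(h),\,h\bigr). \]
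In case (a), $w'=1$ and the homomorphism $w_i$ is lifted to $G$. In case (b), $w'(h)$ acts by $h$ on the summand $\rho$ of $\theta$ and trivially elsewhere, so that the product stays in $SO(n)$. Each $\Phi_i$ is $H$-equivariant, and so descends to $Y$.

A free $H$-complex is now built from $G$ by two kinds of attachment. The product of $H$ with the cone on $G$ is attached by the action map. For each $i$, a cylinder $G\times H\times[0,1]$ is attached by the projection $\mathrm{pr}$ onto $G$ at one end and by $\mathrm{pr}\circ\Phi_i$ at the other. Let $Z$ be the orbit space. It is a finite connected complex containing $X$, over which all the bundles associated to representations of $H$ extend.

\begin{lem}\label{lem:thom}
For a suitable $Q$, independent of $n$ and $G$, the sphere bundle of $\fg$ over $Z$ is stably fibre homotopy trivial at $p$.
\end{lem}

\begin{proof}
Let $I$ be the augmentation ideal of $R(H)$. The first claim is that $I^N$ maps to zero in $K^0(X)$, for $N=4m^2$.

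In case (a), the complex bundle $2\rho$ is stably trivial by (\ref{eq:theta}). Pass to the flag bundle, in whose $K$-theory $K^0(X)$ embeds, and write $\rho=\sum(\xi_i+\xi_i^{-1})$. The exterior powers of $2\rho$ give
\[ \prod_i(1+t\xi_i)^2(1+t\xi_i^{-1})^2=(1+t)^{4m}. \]
Putting $t=-\xi_i$ shows that $(1-\xi_i)^{4m}=0$, and the claim follows.

In case (b), (\ref{eq:theta}) gives $\rho=3-\delta$. Then $\delta=\Lambda^2\rho=4-3\delta$, and so
\begin{equation}\label{eq:delta}
\rho=3-\delta,\qquad 4(\delta-1)=0\qquad\text{in }KO(X).
\end{equation}
The ring $R(O(2))$ is generated by $\rho$ and $\delta$, and $(\delta-1)^3=4(\delta-1)$. The claim follows again.

The quotient $Z/X$ is a wedge of suspensions. So the kernel of $K^0(Z)\to K^0(X)$ has square zero, and $I^{2N}$ maps to zero in $K^0(Z)$.

Choose $l\geq2$ prime to $p$. The group $I/I^{2N}$ is finitely generated, and the Chern character shows that the rational eigenvalues of $\psi^l$ on it are positive powers of $l$. Hence there is a positive integer $Q_0$, depending only on $H$ and $l$, with
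\[ Q_0I\subset(\psi^l-1)I+I^{2N}. \]
By the Adams conjecture \cite{quillen}, $Q_0\,r(x)$ is fibre homotopy trivial at $p$ over $Z$ for every $x\in I$.

Take $Q=4Q_0$. The complexification of $\fg$ is, up to trivial summands, the exterior square, the symmetric square or the tensor square of a representation $a+Qx$, with $a\in\Z$ and $x\in I$. Since
\[ \Lambda^2(Qx)=Q\Lambda^2x+\tbinom Q2x^2, \]
the complexification of $\fg-d$ equals $(Q/2)x'$ for a self-conjugate $x'\in I$. Complexification is injective on $RO(H)$, so $\fg-d=Q_0\,r(x')$.
\end{proof}

The lemma provides a $p$-local map $u\colon Z^{-\fg}\to S^{-d}$ of degree one on the fibres. It assigns an element of $\pi_d^S\otimes\Z_{(p)}$ to each closed $d$-manifold with a $\fg$-structure over $Z$.

The projection $G\to X$ and the left invariant framing give $G$ such a structure. The map to $Z$ extends over the cone, compatibly with the trivialization of $\fg$. So the element assigned to $G$ is $[G]$.

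Define $f(\omega)$ to be the element assigned to $Y\to X$ with the structure (\ref{eq:TY}) altered by $\omega$. It depends only on the unit $J(\omega)$ of $\pi^0(Y)\otimes\Z_{(p)}$. On each component of $Y$, this unit lies in $1+\widetilde\pi^0$ in case (a) and in $\pm1+\widetilde\pi^0$ in case (b). So $J(\cA)$ is a finite $p$-group. Therefore $f$ extends to $\cA\otimes\Z_{(p)}$, and its periods form a submodule of finite index.

The class $\beta U$ arises by applying $U$ to a fixed principal $H$-bundle over $Y\times S^1$. So $\beta$ commutes with the Adams operations on $\widetilde{KO}(S^1\wedge Y_+)$. By the Adams conjecture, $\beta(\psi^lU-U)$ is a period.

In left invariant coordinates, the derivative of $\Phi_i$ is a triangular automorphism of $\fg\oplus\fh$ with diagonal entries $\Ad(w_i(h))^{-1}$ and $1$. Pulling back by $\Phi_i$ therefore alters (\ref{eq:TY}) by $\pm\lambda_i$. It fixes every class in $\cA$, because $\Phi_i$ is equivariant and preserves $h$. Finally, the $i$-th cylinder is a homotopy in $Z$ from $\mathrm{pr}$ to $\mathrm{pr}\circ\Phi_i$, covered by the identity of $\fg$. Hence $f(\omega\pm\lambda_i)=f(\omega)$ for all $\omega$. This proves (III).

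\subsection{The proof of (I) and (II)}
For an $\F$-representation $A$, consider the equivariant maps
\[ \Psi,\Psi'\colon\End_\F(\rho)\oplus\Hom_\F(A,\rho)\longrightarrow\fs\oplus\Hom_\F(A,\rho) \]
given by
\[ \Psi(c,a)=(c^*c-aa^*,\;ca),\qquad\Psi'(c,a)=(cc^*-aa^*,\;c^*a). \]
Two level sets of each map will be compared, as in the familiar wall-crossing for moment maps.

If $\Psi(c,a)=0$, then $(c^*c)^2=c^*c\,aa^*=0$, and so $c=0$ and $a=0$. Being homogeneous, $\Psi$ is proper. The same holds for $\Psi'$.

Regard either map as a proper map of vector bundles over $X$. The inverse image of a section, made transverse by a small perturbation, is a closed $d$-manifold over $X$. Its tangent bundle is stably $TX\oplus\fh\cong\fg$. Any two sections are homotopic, so the resulting class in $\pi_0(X^{-\fg})$ does not depend on the section. The sections to be compared are $(1,0)$ and $(-1,0)$.

Suppose that $\Psi(c,a)=(1,0)$. Then $c$ is invertible, so $a=0$ and $c=h\in H$. The inverse image is $Y$. At $(h,0)$ the derivative is
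\[ (\dot c,\dot a)\longmapsto(x+x^*,\;h\dot a),\qquad x=h^{-1}\dot c . \]
It is surjective, and the skew-adjoint part of $x$ is the left invariant coordinate along $H$. So the induced structure differs from (\ref{eq:TY}) by the automorphism $(\dot c,\dot a)\mapsto(h^{-1}\dot c,h\dot a)$, whose class is $\omega(A)$. This fixes the sign convention for altering a structure.

The inverse image of $(1,0)$ under $\Psi'$ is also $Y$. The derivative is now
\[ (\dot c,\dot a)\longmapsto\bigl(h(x+x^*)h^{-1},\;h^{-1}\dot a\bigr). \]
In the same convention, the structure is altered by $\beta\fs-\beta\rho\otimes(A+\rho)$.

Now suppose that either map takes the value $(-1,0)$. Then $aa^*$ is invertible, so $a$ is surjective. This is impossible when $\dim A<m$, which proves (II).

For (I), take $A=\F^k$. If $\Psi(c,a)=(-1,0)$, then $c=0$ and $a$ belongs to the Stiefel manifold $\{a:aa^*=1\}$. Along this manifold the derivative of $\Psi$ has constant rank. Its kernel is the tangent space and its cokernel is $\Hom_\F(\ker a,\rho)$. The group $H$ acts freely on the Stiefel manifold, with quotient the Grassmannian of $m$-planes in $\F^k$. The cokernel is the pullback of the tangent bundle of the Grassmannian.

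Perturb $\Psi$ equivariantly by means of a vector field on the Grassmannian with nondegenerate zeros. One free orbit remains for each zero, and it contributes a copy of $G\times_HH=G$. Equivariant stable isomorphisms over a free orbit differ by constant matrices. So this copy carries the left invariant structure, up to sign.

In case (a), the group $H$ and the Stiefel manifold are connected, so these signs agree with the indices of the zeros up to an overall sign. The indices add up to the Euler characteristic $\binom km$. In case (b), the number of zeros is congruent to $\binom km$ modulo $2$. This proves (I). \hfill$\square$

\section{The classes of $SU(n)$, $SO(n)$ and $Sp(n)$}\label{sec:standard}

\subsection{Notation and results}
Apart from the central products allowed in (2), the statements of the next theorem are among those asserted in \cite{m03} and \cite{m16}. They are derived here from Theorem \ref{thm:binomial}.

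\begin{thm}\label{thm:standard}
\leavevmode
\begin{enumerate}
\item At the prime $3$, the classes $[SU(n)]$ for $n\geq6$, $[Sp(n)]$ for $n\geq3$ and $[\Spin(n)]$ for $n\geq12$ are zero.
\item At the prime $2$, and for all sufficiently large $n$, the class $[G]$ is zero in each of the following cases: $G=SU(n)$; $G$ maps onto $SO(n)$ and $n$ is odd; $G=SO(n)$ and $n\equiv2$ modulo $4$.
\item For each $s\geq0$ there is an integer $n(s)$ such that $[Sp(n)]=0$ at $2$ whenever $n\geq n(s)$ and $2^s$ is the exact power of $2$ dividing $n+1$.
\item For all sufficiently large $n$, $2[Sp(n)]=0$ at $2$.
\end{enumerate}
\end{thm}

When $H=Sp(m)$, write $\rho_\R$ for the underlying real representation of $\rho$, and set $\gamma=\beta\rho_\R$. Then $\omega(k)=\omega(0)+k\gamma$. Since $f(\omega(0))=0$, property (I) shows that, for $k\geq 0$,
\begin{equation}\label{eq:period}
k\gamma\in\cN\quad\Longrightarrow\quad\tbinom km[G]=0\ \text{ at }p .
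\end{equation}
Congruences between elements of $\cA\otimes\Z_{(p)}$ are taken modulo $\cN$.

\subsection{The prime $3$}
Take $H=Sp(3)$ and the empty list. By (\ref{eq:theta}), the class $\rho-\HH^3$ in $KSp(X)$ is annihilated by $4$. So $\beta\rho\otimes\rho=3\gamma$ at $3$, and $\omega(k)=(k-3)\gamma$.

In $RO(H)$ there is the identity $\psi^2\rho_\R=2(\fh-\fs)$. Together with (\ref{eq:end}) and (III), it gives
\[ \beta\fh+\beta\fs=6\gamma,\qquad 2(\beta\fh-\beta\fs)\equiv\gamma . \]
Thus $\beta\fs\equiv\frac{11}4\gamma$. Property (II) with $A=\HH^2$ now says that $f(-\frac94\gamma)=0$.

Choose a positive integer $k$ which is $3$-adically close to $3/4$. Then $\omega(k)\equiv-\frac94\gamma$, so $\binom k3[G]=0$. But $k\equiv3$ modulo $9$, and so $\binom k3$ is prime to $3$. This proves (1).

\subsection{The unitary and orthogonal groups at the prime $2$}
For $G=SU(n)$, take $H=Sp(m)$ and the list $\{\rho\}$. The automorphism $\Ad(w_1(h))$ moves only the summands $\mathfrak u(\rho)$ and $\Hom_\C(E-\rho,\rho)$ of $\mathfrak u(E)$. The first is isomorphic to $\End_\HH(\rho)$. By (\ref{eq:end}), it contributes the same class as left multiplication by $h$ on $\Hom_\C(\rho,\rho)\cong2\End_\HH(\rho)$. So $\lambda_1$ is the class of left multiplication on $\Hom_\C(E,\rho)$.

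The complex bundle $E$ is stably trivial by (\ref{eq:theta}), and hence $\lambda_1=n\gamma$. If $16$ does not divide $n$, then $\binom nm$ is odd for one of $m=1,2,4,8$. So (\ref{eq:period}) gives $[SU(n)]=0$ for all large $n$ of this kind.

If $16$ divides $n$, use the Hilbert scheme of eight points on a K3 surface. It has complex dimension $16$ and trivial canonical bundle. By G\"ottsche's formula \cite{got}, its Euler characteristic is the coefficient of $t^8$ in
\[ \prod_{i\geq1}(1-t^i)^{-24}\equiv\prod_{i\geq1}(1-t^{8i})^{-3}\pmod 2, \]
which is odd. Lemma \ref{lem:frame}, applied to a product of $n/16$ copies, shows that $[SU(n)]$ has odd order.

Next let $G$ map onto $SO(n)$ with $n$ odd. Take $H=Sp(1)$ and the list $\{\fh,\rho_\R\}$. The bundle $\rho_\R$ is stably trivial over $X$. So is $\fh$, because $\Lambda^2\rho_\R=\fh+3$. The period belonging to a member $W$ of the list is therefore
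\[ \beta(\Lambda^2W)+\beta W\otimes(E-W)=\beta(\Lambda^2W)+(n-\dim W)\beta W . \]
For the two members, these are $(n-2)\beta\fh$ and $\beta\fh+(n-4)\gamma$. Since $n$ is odd, it follows that $\gamma\in\cN$. Then (\ref{eq:period}) gives $[G]=0$.

Finally let $G=SO(n)$ with $n\equiv2$ modulo $4$, and take $H=O(2)$. Since $4$ divides $Q$, equation (\ref{eq:delta}) shows that $E=n$ in $KO(X)$. Hence
\[ \lambda_1=\beta\fh+\beta\rho\otimes(n\delta-\rho). \]
Add this period to the class appearing in (II) for $A=\delta$. By (\ref{eq:end}) and (\ref{eq:delta}), the sum is
\[ \beta\rho\otimes(n-1)\delta=\omega\bigl((n-1)\delta+\rho\bigr)
=\omega\bigl((n-2)\delta+3\bigr)=\omega(n+1). \]
So $f(\omega(n+1))=0$. As $\binom{n+1}2$ is odd, (I) gives $[SO(n)]=0$. This proves (2).

\subsection{The symplectic groups at the prime $2$}
Let $G=Sp(n)$ and $H=Sp(m)$. Write $y_i=\xi_i+\xi_i^{-1}-2$, where the $\xi_i^{\pm1}$ are the weights of $\rho$. Then
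\[ R(H)=\Z[e_1,\ldots,e_m], \]
where $e_i$ is the $i$-th elementary symmetric function of $y_1,\ldots,y_m$. The class $e_i$ is real for even $i$ and quaternionic for odd $i$. Give it weight $i$. The subring $RO(H)$ is spanned by the monomials of even weight and the doubles of those of odd weight.

The $e_i$ are restrictions of the corresponding classes for larger symplectic groups. So (\ref{eq:theta}) implies that every real or quaternionic representation of $H$ is stably trivial over $X$. The period belonging to a quaternionic representation $W$ is therefore
\begin{equation}\label{eq:loop}
\beta(\Sym^2W)+\beta W\otimes(E-W)=\beta(\Sym^2W)+(n-\dim_\HH W)\,\beta W_\R .
\end{equation}
Here $\Sym^2W$ stands for its real form $\mathfrak{sp}(W)$.

For (3), take $m=2^s$ and the list $\{\rho\}$. Then $\beta\fh\equiv(m-n)\gamma$, and (\ref{eq:end}) gives $\beta\fs\equiv(n+m)\gamma$. The class in (II) for $A=\HH^{m-1}$ is thus congruent to $(n+1-m)\gamma=\omega(n+1)$. Hence
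\[ \binom{n+1}{m}[Sp(n)]=0 \]
for large $n$. The coefficient is odd under the hypothesis of (3).

In (4), it may be assumed by (3) that $n$ is odd. Take $m=4$ and the list
\[ \{\rho,\ 2\Lambda^2\rho,\ \Lambda^3\rho,\ 2\Lambda^4\rho\}. \]
The reduced classes of its members span the same group as $e_1,2e_2,e_3,2e_4$.

The group $RO(H)\cap I^2$ is spanned by products of two reduced classes which are both real or both quaternionic. The Leibniz rule $\beta(xx')=\beta x\otimes x'+x\otimes\beta x'$ shows that $\beta$ vanishes on these products. So the calculation may be made in $I/I^2$, where $\gamma=\beta(2e_1)$. There (\ref{eq:loop}) is $\beta$ applied to
\[ q(x)=2nx+\tfrac12\psi^2x, \]
with $x$ the reduced class of $W$. The operation $q$ is additive.

Now $\psi^2y=4y+y^2$ and $\psi^3y=9y+6y^2+y^3$. Modulo $I^2$, the $i$-th power sum of $y_1,\ldots,y_4$ equals $(-1)^{i-1}ie_i$ for $i\leq4$, and is zero for $i>4$. It follows that
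\begin{align*}
q(2e_4)&=(n+64)\cdot4e_4,\\
q(e_3)&=(n+16)\cdot2e_3-32e_4,\\
q(e_1)&=(n+1)\cdot2e_1-e_2,\\
(\psi^3-1)(2e_1)&=8\cdot2e_1-24e_2+3\cdot2e_3 .
\end{align*}
By (III), $\beta$ carries all four into $\cN$. Since $n$ is odd, the first three lines give in turn
\[ \beta(4e_4)\equiv0,\qquad\beta(2e_3)\equiv0,\qquad\beta e_2\equiv(n+1)\gamma . \]
The last line then gives $8\bigl(1-3(n+1)\bigr)\gamma\equiv0$. The factor in brackets is odd, so $8\gamma\in\cN$. Since $\binom84=70$, (\ref{eq:period}) shows that $2[Sp(n)]=0$ at $2$. The proof of Theorem \ref{thm:standard} is complete. \hfill$\square$

\section{Groups of large rank}

\subsection{The main theorem}
Groups whose simple factors are all small are handled by the nilpotence theorem \cite{dhs}, in the following form due to Hopkins and Smith; see \cite[Section 3.5]{hop}. If $\ell(d)$ is the largest Adams--Novikov filtration of a non-zero element of $\pi_d^S$, then
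\begin{equation}\label{eq:curve}
\ell(d)/d\longrightarrow0\quad\text{as }d\longrightarrow\infty .
\end{equation}

\begin{thm}\label{thm:main}
There is an integer $r_0$ such that every compact connected Lie group $G$ of rank at least $r_0$ satisfies
\[ 2\,[G]=0 . \]
If in addition $G$ has trivial centre, or is simple and not simply connected, then $[G]=0$.
\end{thm}

\begin{proof}
By (\ref{eq:ossa}), only the primes $2$ and $3$ matter. Choose $r_1>8$ so that parts (1), (2) and (4) of Theorem \ref{thm:standard}, and part (3) with $s=0$, apply in all ranks at least $r_1$.

Suppose first that every simple factor of $G$ has rank less than $r_1$. Then $d\leq c\cdot\operatorname{rank}G$ for a constant $c$. By Knapp's theorem \cite{knapp}, the filtration of $[G]$ is at least $d/c$. So (\ref{eq:curve}) gives $[G]=0$ once the rank is large.

Otherwise, write $G$ in the form (\ref{eq:central}) with $G_1$ classical of rank at least $r_1$.

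If $G_1=SU(n)$, then $[G_1]=0$ by Theorem \ref{thm:standard}. So $[G]=0$ by Theorem \ref{thm:quotients}(1).

If $G_1=\Spin(2n+1)$, then $[G]=0$ at $2$ by Theorem \ref{thm:standard}(2). It vanishes at $3$ by Theorem \ref{thm:standard}(1) and Lemma \ref{lem:cover}.

If $G_1=Sp(n)$, then $[G]=0$ at $3$ for the same reason. At $2$, the class $[Sp(n)]$ is zero for even $n$ and has order at most two for odd $n$. This gives $2[G]=0$, directly when $D=1$ and by Theorem \ref{thm:quotients}(2) otherwise. The same theorem gives $[PSp(n)]=0$ for both parities of $n$.

If $G_1=\Spin(2n)$, then $2[G]=0$ by Theorem \ref{thm:quotients}(3). That theorem shows also that every proper quotient of $\Spin(2n)$ bounds when $n$ is even. For odd $n$, the proper quotients are $SO(2n)$ and $PSO(2n)$. The first bounds by Theorem \ref{thm:standard}(2), and the class of the second is a multiple of the class of the first.

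This proves the first assertion and the assertion about simple groups. A group with trivial centre is a direct product of simple adjoint groups. If one of them has rank at least $r_1$, then it is not simply connected and so bounds, and the product bounds with it. If none does, the bounded case treated above applies.
\end{proof}

\subsection{The remaining cases}\label{sec:left}
The proof shows that a counterexample to (\ref{eq:conj}) of large rank must have a large simple factor, and that all its large factors must be of type $C$ or $D$.

Among simple groups, only $Sp(n)$ and $\Spin(2n)$ are left. Lemma \ref{lem:frame} applied to $(\HH P^2)^k$, together with Theorem \ref{thm:quotients}(3), shows that $\Spin(8k)$ bounds. By Theorem \ref{thm:standard}, for each $s$ there are only finitely many $n$ such that $[Sp(n)]\neq0$ and $n+1$ is not divisible by $2^s$. The integers $n$ with $[Sp(n)]\neq0$ therefore have density zero. The methods of this paper do not decide the classes of $Sp(2^s-1)$ for large $s$, or of $\Spin(2n)$ for large $n$ not divisible by $4$.

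\begin{remark}\label{rem:minami}
The simple groups just mentioned fall under the statement of \cite{m16}. The proof of that statement given in \cite{m22} chooses a circle $S\subset G$, with associated line bundle $\xi$ over $G/S$, and concludes that $j(\xi)=0$ in $\pi^{-1}(G/S)$ at $2$ and at $3$. This conclusion cannot hold when $G$ is simply connected. In that case $\pi_2(G/S)\cong\Z$, and $\xi$ restricts to a Hopf bundle on a generating sphere. The value of $j(\xi)$ on this sphere is $\pm[SU(2)]$, which generates $\pi_3^S\cong\Z/24$. For this reason the cases above are treated here as unsettled.
\end{remark}

\end{document}
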